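\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Projectively induced Ricci-flat metrics]{Projectively induced Ricci-flat K\"ahler metrics are flat}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Loi, Salis and Zuddas: a Ricci-flat K\"ahler metric that admits a local K\"ahler immersion into a complex projective space, of finite or infinite dimension, is flat. No symmetry, completeness or stability under rescaling is assumed. We first extend the immersed germ to a complete manifold. We then continue its diastasis analytically over a suitable rescaled limit, by means of a complex-valued Monge--Amp\`ere equation. When the limit is a cone, a closed Reeb orbit of period less than $2\pi$ makes the diastasis multivalued, which is impossible. We show that every Sasaki--Einstein manifold other than the round sphere has such an orbit.
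\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and statement of the main results}

We call a K\"ahler metric \emph{projectively induced} when it is locally the pullback of the Fubini--Study metric under a holomorphic immersion into $\CP^N$, $N\le\infty$. Here $\CP^\infty$ is the projective space of the Hilbert space $\ell^2$. The flat metric of $\C^n$ has this property, through the map
\begin{equation}\label{eq:fock}
z\longmapsto\bigl[z^\alpha/\sqrt{\alpha!}\,\bigr]_{\alpha\in\mathbb N^n}\in\CP^\infty .
\end{equation}
Loi, Salis and Zuddas \cite{LSZ} conjectured that there are no other Ricci-flat examples.

For $N<\infty$ the conjecture is known. Hulin showed that an Einstein germ in $\CP^N$ extends to a complete immersed submanifold \cite{Hulin96}, and that a compact one has positive Einstein constant \cite{Hulin00}. Arezzo, Li and Loi \cite{ALL} excluded complete noncompact Ricci-flat submanifolds, using Gromov--Hausdorff limits.

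For $N=\infty$ the earlier results concern metrics with symmetry. They include radial metrics \cite{LSZ,ALPZradial}, Calabi's metrics on canonical bundles \cite{LZZ}, cones over regular Sasakian manifolds \cite{MTZ}, and the Taub--NUT metric and fibrewise radial bundle metrics \cite{Huang}. The work closest to ours is that of Arezzo, Loi, Placini and Zedda \cite{ALPZ}. They restrict the metric to a holomorphic curve on which it is radial, and use Pringsheim's theorem to show that a branch point of the potential obstructs all multiples of the metric at once. This excludes the Taub--NUT, Candelas--de la Ossa, Stenzel and Gibbons--Hawking ALE metrics. The general conjecture is left open there.

Our main result proves it.

\begin{theorem}\label{thm:main}
Let $(M,g)$ be a connected Ricci-flat K\"ahler manifold. If a non-empty open subset of $M$ admits a K\"ahler immersion into $\CP^N$ for some $N\le\infty$, then $g$ is flat.
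\end{theorem}

Since rescaling preserves Ricci-flatness, and K\"ahler immersions are unique by Calabi's rigidity theorem \cite{Calabi}, we obtain the following.

\begin{corollary}\label{cor:main}
No positive multiple of a non-flat Ricci-flat K\"ahler metric is projectively induced. Every Ricci-flat K\"ahler submanifold of $\CP^\infty$ is locally congruent, inside its projective span, to the image of \eqref{eq:fock}.
\end{corollary}

The corollary contains the four Ricci-flat cases of \cite[Theorem~1.2]{ALPZ}. It applies equally to metrics that have no symmetry or no explicit description. The curvature hypothesis cannot be weakened to zero scalar curvature, because the Burns--Simanca metric is projectively induced \cite{LSZ}. We do not treat the scalar-flat metrics and the indefinite targets that are also considered in \cite{ALPZ}.

The proof uses two results of independent interest. The first carries the Ricci-flat case of Hulin's extension theorem over to infinite codimension.

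\begin{theorem}\label{thm:complete}
Every germ of an $n$-dimensional Ricci-flat complex submanifold of $\CP^\infty$ extends to a K\"ahler immersion $f\colon M\to\CP^\infty$ of a complete connected Ricci-flat K\"ahler manifold. The injectivity radius of $M$ is bounded below, and its curvature is bounded together with all derivatives, in terms of $n$ only.
\end{theorem}

For the second, a \emph{Ricci-flat K\"ahler cone} is a manifold $C=(0,\infty)\times Y$, with $Y$ compact and connected, carrying a Ricci-flat K\"ahler metric of the form $dr^2+r^2g_Y$. Its \emph{Reeb flow} $a_\theta$ is the flow of $J(r\partial_r)$, and consists of holomorphic isometries.

\begin{theorem}\label{thm:reeb}
Let $C$ be a Ricci-flat K\"ahler cone of complex dimension $d\ge2$. If $Y$ is not the unit round sphere, then the Reeb flow has a closed orbit of period less than $2\pi$.
\end{theorem}

This is a version of the Kobayashi--Ochiai theorem \cite{KO} for arbitrary Reeb fields. It is closely related to the bound of Li and Zhou \cite{LiZhou} on the minimal log discrepancy of an isolated Fano cone singularity, which they obtain from orbifold rational curves. Our proof uses only the Hilbert series of the cone.

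As in \cite{ALPZ,Huang}, the obstruction behind Theorem~\ref{thm:main} is that the diastasis of an immersed manifold is globally defined, whereas its analytic continuation turns out to be multivalued. In those papers the continuation is computed from an explicit potential. Here it comes from elliptic regularity. A complete non-flat Ricci-flat K\"ahler manifold has a rescaled limit of one of three types: a product $\C^l\times C$ with a non-Euclidean cone, a flat manifold that is not simply connected, or a space covered by the product of $\C^l$ with a compact simply connected manifold. In the first case the complexified Monge--Amp\`ere equation remains elliptic along the graph of $a_\theta$ for $|\theta|<\pi$. The diastasis can therefore be continued halfway around a short Reeb orbit in both directions, and the two results disagree. The second case is similar and easier. In the third case $M$ is covered by compact subvarieties, which we exclude by induction on the dimension.

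The paper is organized as follows. Section~\ref{sec:complete} proves Theorem~\ref{thm:complete}. Section~\ref{sec:cont} develops the continuation of the diastasis, and Section~\ref{sec:reeb} proves Theorem~\ref{thm:reeb}. Section~\ref{sec:limits} constructs the rescaled limit, and Section~\ref{sec:compact} deals with compact factors. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}.

\section{Bochner coordinates and complete extensions}\label{sec:complete}

A potential of $g$ is a function $p$ with $g_{j\bar k}=p_{j\bar k}$, so that $|z|^2$ is a potential of the Euclidean metric. We write $B_\rho$ for the ball of radius $\rho$ in $\C^n$, and regard every $\CP^N$ as a subspace of $\CP^\infty$. If $F$ is a local holomorphic lift to $\ell^2$ of a K\"ahler immersion, then $\log\|F\|^2$ is a potential. Calabi's criterion \cite{Calabi} says that a real-analytic K\"ahler metric is projectively induced near a point if and only if the matrix of Taylor coefficients of $e^{D}-1$ is positive semidefinite, where $D$ is the diastasis centred at that point.

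Consider a germ of an $n$-dimensional complex submanifold of $\CP^\infty$. For suitable orthonormal vectors $e_0,\dots,e_n$ it is parametrized by
\begin{equation}\label{eq:graph}
F(z)=e_0+\sum_{j=1}^nz_je_j+G(z),\qquad G\perp e_0,\dots,e_n,\qquad G=O(|z|^2).
\end{equation}
The $z_j$ are Bochner coordinates, and $\log\|F\|^2$ is the diastasis centred at $0$.

\begin{lemma}\label{lem:radius}
If the germ is Ricci-flat, then $\det(g_{j\bar k})=1$ and $F$ extends holomorphically to $B_{1/n}$, where $\|F(z)\|\le(1-n|z|)^{-1/n}$.
\end{lemma}

\begin{proof}
Put $K(z,\bar w)=\langle F(z),F(w)\rangle$ and $A_{j\bar k}=\partial_{z_j}\partial_{\bar w_k}\log K$. Ricci-flatness gives $\log\det A(z,\bar w)=h(z)+\overline{h(w)}$ with $h$ holomorphic. By \eqref{eq:graph}, $A(z,0)$ is the identity matrix. Hence $h$ is constant and $\det A=1$. In terms of Gram determinants this reads
\[
\|W\|^2=\|F^{\otimes(n+1)}\|^2,\qquad W=F\wedge\partial_1F\wedge\dots\wedge\partial_nF .
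\]
Denote homogeneous parts of degree $k$ by a subscript. The terms of bidegree $(k,k)$ give $\|W_k(z)\|=\|(F^{\otimes(n+1)})_k(z)\|$ for every $z$.

Subtracting $\sum z_j\partial_jF$ from the first factor, we have
\[
W=\Bigl(e_0+G-\sum z_j\partial_jG\Bigr)\wedge(e_1+\partial_1G)\wedge\dots\wedge(e_n+\partial_nG).
\]
So $W$ has the mutually orthogonal components $\pm e_0\wedge\dots\wedge\widehat{e_j}\wedge\dots\wedge e_n\wedge\partial_jG$, for $j=1,\dots,n$. For $|z|=1$ and $k\ge1$, Euler's identity and the Cauchy--Schwarz inequality now give
\[
(k+1)\|F_{k+1}(z)\|\le\|W_k(z)\|\le\sum_{k_0+\dots+k_n=k}\|F_{k_0}(z)\|\cdots\|F_{k_n}(z)\|.
\]
Also $\|F_0\|=\|F_1(z)\|=1$. By induction, $\|F_k(z)\|$ is at most the $k$-th Taylor coefficient of the solution $y(t)=(1-nt)^{-1/n}$ of $y'=y^{n+1}$, $y(0)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complete}]
As in \cite{Hulin96,Li}, we use the space of all germs of $n$-dimensional Ricci-flat complex submanifolds. Each such submanifold gives a chart of this space, by sending a point to the germ at that point. The space is Hausdorff. Indeed, germs with different base points or tangent spaces are separated by continuity. Two germs with the same base point and tangent space are graphs \eqref{eq:graph} over a common ball, and if these graphs agree near one point then they are equal.

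Let $M$ be the component containing the given germ, let $f$ be the base point map, and give $M$ the induced metric. By Lemma~\ref{lem:radius}, every $x\in M$ is the centre of a holomorphic embedding $B_{1/n}\to M$, which we call a \emph{Bochner chart}. On $B_{1/(2n)}$ we have $1\le\|F\|\le2$. Cauchy's estimates therefore bound $g_{j\bar k}$ and all its derivatives on $B_{1/(4n)}$. Since the determinant is $1$, the matrix $(g_{j\bar k})$ is also bounded below there. Thus a geodesic ball about $x$ of radius $r_0=r_0(n)>0$ is relatively compact in the chart. Completeness and the stated bounds follow.
\end{proof}

From now on $(M,g,J)$ and $f$ are as in Theorem~\ref{thm:complete}. If $F$ and $F'$ are lifts of $f$ in two holomorphic charts, with coordinates $z$ and $w$, put $K(z,\bar w)=\langle F(z),F'(w)\rangle$. The diastasis
\[
D=\log\|F(z)\|^2+\log\|F'(w)\|^2-2\log|K(z,\bar w)|
\]
is independent of the lifts. It is a function $M\times M\to[0,+\infty]$ that vanishes on the diagonal.

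\begin{lemma}\label{lem:det}
For any two charts, wherever $K\ne0$ we have
\begin{equation}\label{eq:det}
\bigl|\det(\partial_{z_j}\partial_{\bar w_k}\log K)\bigr|^2=\det(g_{j\bar k})(z)\,\det(g_{j\bar k})(w).
\end{equation}
Moreover, $M$ is not compact.
\end{lemma}

\begin{proof}
The quotient of the two sides of \eqref{eq:det} does not depend on the charts or lifts. It is a real-analytic function on the complement of a proper analytic subset of $M\times\bar M$, and this complement is connected. Near the diagonal it equals $1$, by the proof of Lemma~\ref{lem:radius}. This proves \eqref{eq:det}.

The second assertion is Hulin's argument \cite{Hulin00}. The Bochner coordinates $z_j=\langle F,e_j\rangle/\langle F,e_0\rangle$ at a point are meromorphic functions on $M$. By analytic continuation, the map $z\colon\{\langle F,e_0\rangle\ne0\}\to\C^n$ pulls the Euclidean volume form back to that of $M$. If $M$ were compact, the image of this dominant meromorphic map would have full measure, and $M$ would have infinite volume.
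\end{proof}

\section{Analytic continuation of the diastasis}\label{sec:cont}

\subsection{A complex-valued Monge--Amp\`ere equation}
Call a smooth function $\varphi\colon\bar B_1\to\C$ \emph{admissible} if $\det(\varphi_{j\bar k})$ is constant and, for some $\gamma\in\R$, the matrix $e^{-i\gamma}(\varphi_{j\bar k})$ has positive definite Hermitian part at every point. The \emph{polarization} of a real-analytic function $\varphi$ is the function $\hat\varphi(z,\bar w)$, holomorphic in $(z,\bar w)$, with $\hat\varphi(z,\bar z)=\varphi(z)$.

The next lemma is a uniform version of analytic regularity for elliptic equations \cite{Morrey}. We prove it by the parameter trick of Angenent \cite{Angenent}.

\begin{lemma}\label{lem:analytic}
Let $\mathcal K$ be a set of admissible functions that is compact in $C^3(\bar B_1)$. There is $\delta>0$ with the following property. Let $\varphi\in\mathcal K$, and let $\varphi_\nu$ be smooth functions such that each $\det((\varphi_\nu)_{j\bar k})$ is constant and $\varphi_\nu\to\varphi$ in $C^3(\bar B_1)$. Then $\varphi$, and $\varphi_\nu$ for large $\nu$, have polarizations on $B_\delta\times B_\delta$, and $\hat\varphi_\nu\to\hat\varphi$ uniformly there.
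\end{lemma}

\begin{proof}
Fix $\varphi\in\mathcal K$, and put $S=(\varphi_{j\bar k})$ and $\kappa_0=\det S\neq0$. The cofactor matrix $(b^{j\bar k})=\kappa_0(S^{-1})^T$ is divergence free. So the linearization of $u\mapsto\det(u_{j\bar k})$ at $\varphi$ is
\[
Lu=\sum_{j,k}\partial_j(b^{j\bar k}u_{\bar k}).
\]
The matrix $e^{i\gamma}S^{-1}$ has positive definite Hermitian part. Hence $\kappa_0^{-1}e^{i\gamma}L$ is strongly elliptic, and for $u$ vanishing on $\partial B_1$ we have
\[
-\re\int\bar u\,\kappa_0^{-1}e^{i\gamma}Lu\ \ge\ \varepsilon\int\sum_k|u_{\bar k}|^2=\frac\varepsilon4\int|\nabla u|^2
\]
with $\varepsilon>0$. By Schauder theory \cite{ADN}, the map $u\mapsto(Lu,u|_{\partial B_1})$ is an isomorphism from $C^{2,\alpha}(\bar B_1)$ onto $C^{0,\alpha}(\bar B_1)\times C^{2,\alpha}(\partial B_1)$.

Choose a real $\zeta\in C_c^\infty(B_1)$ with $\zeta(0)=1$. For small $\xi\in\R^{2n}$, the map $T_\xi(x)=x+\zeta(x)\xi$ is a diffeomorphism of $\bar B_1$ that fixes the boundary. If $\det(\psi_{j\bar k})=\kappa$, then $u=\psi\circ T_\xi$ solves
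\begin{equation}\label{eq:param}
\det(L^\xi_jL^\xi_{\bar k}u)=\kappa,\qquad u|_{\partial B_1}=\beta,
\end{equation}
with $\beta=\psi|_{\partial B_1}$. Here $L^\xi_j$ and $L^\xi_{\bar k}$ are the pullbacks of $\partial_j$ and $\partial_{\bar k}$ under $T_\xi$. Their coefficients are linear in the entries of $(I+\xi\otimes d\zeta)^{-1}$. So \eqref{eq:param} makes sense for small $\xi\in\C^{2n}$, and depends holomorphically on $(\xi,\kappa,\beta,u)$.

By the holomorphic implicit function theorem, \eqref{eq:param} has a unique solution $u=U(\xi,\kappa,\beta)$ near $\varphi$ in $C^{2,\alpha}$ for all $(\xi,\kappa,\beta)$ near $(0,\kappa_0,\varphi|_{\partial B_1})$. The map $U$ is holomorphic, and we may assume that it is Lipschitz. If $\psi$ has constant determinant $\kappa$ and is $C^3$-close to $\varphi$, then uniqueness gives
\[
\psi(\xi)=\psi\circ T_\xi(0)=U(\xi,\kappa,\psi|_{\partial B_1})(0)
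\]
for all real $\xi$ in a ball independent of $\psi$. The right-hand side extends $\psi$ holomorphically to a fixed complex ball, and depends continuously on $\psi$. Thus one $\delta$ works on a $C^3$-neighbourhood of $\varphi$. Finitely many such neighbourhoods cover $\mathcal K$.
\end{proof}

\subsection{Approximations}

\begin{definition}
Let $(X,g_X,J_X)$ be a Ricci-flat K\"ahler manifold of dimension $n$, not necessarily complete. An \emph{approximation} of $X$ consists of numbers $c_\nu>0$ and local diffeomorphisms $\Psi_\nu\colon U_\nu\to M$, defined on open sets exhausting $X$, such that
\[
c_\nu\Psi_\nu^*g\to g_X,\qquad \Psi_\nu^*J\to J_X\qquad\text{in }C^\infty_{\rm loc}.
\]
We then say that $M$ \emph{approximates} $X$, and put $D_\nu(x,x')=c_\nu D(\Psi_\nu(x),\Psi_\nu(x'))$.
\end{definition}

An approximation lifts to any covering of $X$. If $\sigma$ is an automorphism of $X$ with $\sigma^*g_X=s^2g_X$, then $(s^{-2}c_\nu,\Psi_\nu\circ\sigma)$ is again an approximation.

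A \emph{special chart} is a holomorphic embedding $\chi\colon B_3\to X$ in which $\det(g_{j\bar k})$ is constant. Every point is the centre of one. Indeed, locally $\det(g_{j\bar k})=|h|^2$ with $h$ holomorphic, and it suffices to replace $z_n$ by $\int_0^{z_n}h\,dz_n$ and rescale.

\begin{lemma}\label{lem:charts}
Fix an approximation, a special chart $\chi$ and a potential $p$ of $\chi^*g_X$. For large $\nu$ there are embeddings $\chi_\nu\colon B_2\to X$ such that $\Psi_\nu\circ\chi_\nu$ is holomorphic, and holomorphic lifts $F_\nu$ of $f\circ\Psi_\nu\circ\chi_\nu$, with the following properties. The function $p_\nu=c_\nu\log\|F_\nu\|^2$ has constant determinant, and $\chi_\nu\to\chi$, $p_\nu\to p$ in $C^\infty_{\rm loc}$.
\end{lemma}

\begin{proof}
We shrink the ball slightly at each step. For large $\nu$ the function $|z|^2$ is uniformly strictly plurisubharmonic for $J_\nu=(\Psi_\nu\circ\chi)^*J$, and $\bar\partial_{J_\nu}z_j\to0$ smoothly. H\"ormander's $L^2$ estimate \cite{Hormander} and interior elliptic estimates give $J_\nu$-holomorphic coordinates that converge smoothly to $z$. In these coordinates the determinant of the rescaled metric is $|h_\nu|^2$, with $h_\nu$ holomorphic and converging to a non-zero constant. Changing the last coordinate as above makes the determinant constant and preserves the convergence. The $\partial\bar\partial$-lemma on a ball then gives potentials $p_\nu\to p$. Finally, any lift can be multiplied by a nowhere vanishing holomorphic function so that $c_\nu\log\|F_\nu\|^2=p_\nu$.
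\end{proof}

In the following lemma, the point is that $\delta$ depends neither on the approximation nor on the size of the neighbourhood in (b).

\begin{lemma}\label{lem:step}
Fix an approximation, and let $\chi$ and $p$ be as above. Let $a$ be a holomorphic isometry of $X$. Let $\varphi$ be real analytic on $B_2$ with $\varphi|_{\bar B_1}\in\mathcal K$, where $\mathcal K$ and $\delta$ are as in Lemma~\ref{lem:analytic}. Then
\begin{equation}\label{eq:conv}
D_\nu(a\chi(z),\chi(w))\longrightarrow p(z)+p(w)-2\re\hat\varphi(z,\bar w)
\end{equation}
locally uniformly on $B_\delta\times B_\delta$ in each of the following cases:
\begin{enumerate}
\item[(a)] $a$ is the identity and $\varphi=p$;
\item[(b)] \eqref{eq:conv} holds locally uniformly on some neighbourhood of the diagonal of $B_2\times B_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:charts} to $a\circ\chi$ and to $\chi$, obtaining $(\chi_\nu,F_\nu,p_\nu)$ and $(\chi'_\nu,F'_\nu,p'_\nu)$. In case (a) we take the two triples to be equal. With $K_\nu(z,\bar w)=\langle F_\nu(z),F'_\nu(w)\rangle$ we have, on all of $B_2\times B_2$,
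\begin{equation}\label{eq:Dnu}
D_\nu(\chi_\nu(z),\chi'_\nu(w))=p_\nu(z)+p'_\nu(w)-2c_\nu\log|K_\nu(z,\bar w)|.
\end{equation}
We claim that, after multiplying $F_\nu$ by constants of modulus one,
\[
K_\nu(z,\bar z)=\exp(\varphi_\nu(z)/c_\nu),
\]
where the $\varphi_\nu$ have constant determinants and converge to $\varphi$ in $C^3(\bar B_1)$.

In case (a) take $\varphi_\nu=p_\nu$. In case (b), \eqref{eq:Dnu} shows that $c_\nu\log|K_\nu|\to\re\hat\varphi$ uniformly on the convex set $V=\{|z|,|w|<3/2,\ |z-w|<\eta\}$, for some $\eta>0$. So $K_\nu$ has no zeros on $V$ for large $\nu$. After adding imaginary constants, the holomorphic functions $\psi_\nu=c_\nu\log K_\nu$ converge to $\hat\varphi$ locally uniformly on $V$. By \eqref{eq:det}, the holomorphic function $\det(\partial_{z_j}\partial_{\bar w_k}\psi_\nu)$ has constant modulus, so it is constant. The functions $\varphi_\nu(z)=\psi_\nu(z,\bar z)$ prove the claim.

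By Lemma~\ref{lem:analytic}, $\hat\varphi_\nu\to\hat\varphi$ uniformly on $B_\delta\times B_\delta$. On this set the holomorphic functions $K_\nu$ and $\exp(\hat\varphi_\nu/c_\nu)$ agree along the diagonal, hence everywhere. Now \eqref{eq:conv} follows from \eqref{eq:Dnu}, because $\chi_\nu\to a\circ\chi$ and $\chi'_\nu\to\chi$ smoothly.
\end{proof}

\subsection{Flat limits and conical limits}

\begin{proposition}\label{prop:flat}
If $M$ approximates a complete connected flat manifold $X$, then $X=\C^n$.
\end{proposition}

\begin{proof}
Let $q\colon\C^n\to X$ be the universal covering. For each $R>0$, the maps $z\mapsto\Psi_\nu(q(Rz))$ and the scales $R^{-2}c_\nu$ form an approximation of $\C^n$. Apply Lemma~\ref{lem:step}(a) with $\varphi=p=|z|^2$. We get $D_\nu(q(z),q(w))\to|z-w|^2$ for $|z|,|w|<\delta R$, and so for all $z,w$. Since $D_\nu$ vanishes on the diagonal, $q$ is injective.
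\end{proof}

\begin{proposition}\label{prop:cone}
Suppose that $M$ approximates $X=\C^l\times C$, where $C$ is a Ricci-flat K\"ahler cone of dimension $d\geq1$. Then the Reeb flow of $C$ has no closed orbit of period less than $2\pi$.
\end{proposition}

\begin{proof}
Write points of $X$ as $x=(t,y)$, and let $a_\theta$ act on the second factor. The function $p=|t|^2+r^2$ is a potential on $X$. Let $\phi(y,\bar y')$ be the polarization of $r^2$, defined near the diagonal of $C\times C$. The holomorphic vector field $E=\frac12(r\partial_r-iJr\partial_r)$ satisfies $E(r^2)=r^2$. Polarizing this identity gives
\begin{equation}\label{eq:euler}
\phi(a_sy,\bar y')=e^{is}\phi(y,\bar y')
\end{equation}
as long as the flow line stays in the domain of $\phi$. Near the diagonal of $X\times X$ define
\[
D^\theta(x,x')=|t-t'|^2+r(y)^2+r(y')^2-2\re\bigl(e^{i\theta}\phi(y,\bar y')\bigr).
\]
This equals $p(x)+p(x')-2\re\hat\varphi^\theta$, where $\varphi^\theta=|t|^2+e^{i\theta}r^2$. Consider the following statement.
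\begin{enumerate}
\item[$(P_\theta)$] For every approximation of $X$ and every $x_0\in X$, the functions $D_\nu(a_\theta x,x')$ converge to $D^\theta(x,x')$ uniformly on some neighbourhood of $(x_0,x_0)$.
\end{enumerate}
We show that $(P_\theta)$ holds for $|\theta|<\pi$.

Translations of $\C^l$ and dilations of $X$ commute with $a_\theta$. They send approximations to approximations, and they rescale $D^\theta$ by the same factor as the metric. It is therefore enough to check $(P_\theta)$ for $x_0$ in the compact set $\{0\}\times Y$, where $Y=\{r=1\}$.

Fix $\theta_0<\pi$. In a special chart the determinant of $(\varphi^\theta_{j\bar k})$ is $e^{id\theta}\det(g_{j\bar k})$, which is constant. The Hermitian part of $e^{-i\theta/2}(\varphi^\theta_{j\bar k})$ is $\cos(\theta/2)(g_{j\bar k})$. Hence the functions $\varphi^\theta$ with $|\theta|\le\theta_0$ form a compact family of admissible functions. For each special chart $\chi$ let $\delta=\delta(\chi)$ be the constant of Lemma~\ref{lem:analytic} for this family. We decrease it so that $\phi$ is defined on $\chi(B_\delta)\times\chi(B_\delta)$. Cover $\{0\}\times Y$ by finitely many of the sets $\chi(B_{\delta/2})$. Choose $\varepsilon>0$ such that $a_s\chi(B_{\delta/2})\subset\chi(B_\delta)$ for $|s|<\varepsilon$ and each of these charts.

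Lemma~\ref{lem:step}(a) gives $(P_0)$. Suppose that $(P_\theta)$ holds for some $|\theta|\le\theta_0$. By Lemma~\ref{lem:step}(b), for every approximation and each of our charts, $D_\nu(a_\theta x,x')\to D^\theta(x,x')$ locally uniformly on $\chi(B_\delta)\times\chi(B_\delta)$. For $x,x'\in\chi(B_{\delta/2})$ and $|s|<\varepsilon$, \eqref{eq:euler} then gives
\[
D_\nu(a_{\theta+s}x,x')\longrightarrow D^\theta(a_sx,x')=D^{\theta+s}(x,x')
\]
locally uniformly. So $(P_{\theta+s})$ holds. Since $\varepsilon$ does not depend on $\theta\in[-\theta_0,\theta_0]$, we obtain $(P_\theta)$ on this interval, and hence for all $|\theta|<\pi$. In particular,
\begin{equation}\label{eq:cos}
\lim_\nu D_\nu(a_\theta x,x)=2-2\cos\theta\qquad(x\in\{0\}\times Y,\ |\theta|<\pi).
\end{equation}

Suppose now that $a_Px=x$ for some $x\in\{0\}\times Y$ and $0<P<2\pi$. Then $a_{s+P/2}x=a_{s-P/2}x$. For small $s$, \eqref{eq:cos} gives $\cos(s+P/2)=\cos(s-P/2)$, that is, $\sin s\,\sin(P/2)=0$. This is a contradiction.
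\end{proof}

\section{Short Reeb orbits}\label{sec:reeb}

We need the following consequence of Obata's theorem \cite{Obata}, which also underlies the Lichnerowicz obstruction of \cite{GMSY}.

\begin{lemma}\label{lem:obata}
Let $Y$ be a compact connected manifold of dimension $m\ge2$, or a circle of length at most $2\pi$. Suppose that the cone over $Y$ is Ricci-flat and carries a non-zero harmonic function homogeneous of degree one. Then $Y$ is the unit round sphere.
\end{lemma}

\begin{proof}
We have $\mathrm{Ric}_Y=(m-1)g_Y$, and the function restricts to an eigenfunction on $Y$ with eigenvalue $m$. For $m\ge2$ this is the equality case of Obata's theorem. For a circle the claim is immediate.
\end{proof}

Let $C$ be a Ricci-flat K\"ahler cone of dimension $d\geq2$. By \cite[Theorem~3.1]{vC11} and \cite[Proposition~3.2]{vC10}, adding the vertex $o$ gives a normal affine variety with a rational singularity at $o$. Its coordinate ring $R=\bigoplus_{\lambda\ge0}R_\lambda$ is graded by the degree of homogeneity, and $a_\theta$ acts on $R_\lambda$ by $e^{i\lambda\theta}$. We have $R_0=\C$, and $R$ has homogeneous generators $x_1,\dots,x_q$ of real degrees $\lambda_j>0$. Since the singularity is rational, $R$ is Cohen--Macaulay \cite[Theorem~5.10]{KM}.

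Let $\Omega=\bigoplus_\mu\Omega_\mu$ be the canonical module, that is, the module of algebraic $d$-forms on $C$. It is graded by $\mathcal L_{r\partial_r}\eta=\mu\eta$. Put
\[
H(s)=\sum_\lambda\dim R_\lambda\,e^{-\lambda s},\qquad H_\Omega(s)=\sum_\mu\dim\Omega_\mu\,e^{-\mu s}\qquad(\re s>0).
\]
The function $H$ is the index character of \cite{MSY}. By the Hilbert--Serre theorem, both series are finite exponential sums divided by $\prod_j(1-e^{-\lambda_js})$. So they are meromorphic on $\C$, with poles only on the imaginary axis. Dualizing a graded free resolution of $R$ of length $q-d$ over $\C[x_1,\dots,x_q]$ gives Stanley's identity \cite{Stanley}
\begin{equation}\label{eq:stanley}
H_\Omega(s)=(-1)^dH(-s).
\end{equation}

\begin{lemma}\label{lem:hilbert}
\begin{enumerate}
\item[(i)] Every pole of $H$ has order at most $d$.
\item[(ii)] If $a_P$ has no fixed point in $C$, then $H$ is holomorphic at $iP$.
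\item[(iii)] If $\Omega_\mu\ne0$, then $\mu\ge d$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Elements of $R$ of degree at most $\Lambda$ are polynomials in the $x_j$ of ordinary degree $O(\Lambda)$. They span a space of dimension $O(\Lambda^d)$. Hence $|H(x+iy)|\le H(x)=O(x^{-d})$ as $x\to0^+$.

(ii) Let $I$ be the set of $j$ with $e^{iP\lambda_j}\ne1$. The common zeros of the $x_j$, $j\in I$, are the fixed points of $a_P$, so $o$ is the only one. Thus $R$ is a finite module over $\C[x_j:j\in I]$. It follows that $H$ is a finite exponential sum divided by $\prod_{j\in I}(1-e^{-\lambda_js})$, which does not vanish at $iP$.

(iii) Let $0\ne\eta\in\Omega_\mu$. Then $\log|\eta|=(\mu-d)\log r+h$, where $h$ is a function on $Y$ with values in $[-\infty,\infty)$. Since $C$ is Ricci-flat, $\log|\eta|$ is harmonic where $\eta\ne0$. At a maximum point of $h$ we get $(\mu-d)\Delta\log r\ge0$. But $\Delta\log r=(2d-2)/r^2>0$.
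\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reeb}]
Suppose that $a_P$ has no fixed point in $C$ for $0<P<2\pi$. By Lemma~\ref{lem:hilbert}(i) and (ii), the function
\[
Q(s)=(1-e^{-s})^dH(s)
\]
is holomorphic near the closed segment $[0,2\pi i]$. For $\re s>0$, using \eqref{eq:stanley} for the second formula, we have
\begin{equation}\label{eq:two}
\begin{aligned}
Q(s)&=\sum_\lambda\dim R_\lambda\,e^{-\lambda s}(1-e^{-s})^d,\\
Q(-s)&=\sum_\mu\dim\Omega_\mu\,e^{-(\mu-d)s}(1-e^{-s})^d.
\end{aligned}
\end{equation}
All the exponents $\lambda$ and $\mu-d$ are non-negative, by Lemma~\ref{lem:hilbert}(iii).

For $\lambda>0$ and $x>0$, the binomial expansion gives
\[
\im\int_0^{2\pi}e^{-\lambda(x+iy)}(1-e^{-x-iy})^d\,dy=-(1-\cos2\pi\lambda)\int_x^\infty e^{-\lambda u}(1-e^{-u})^d\,du.
\]
For $\lambda=0$ the left-hand side is zero. Put $w(0)=0$ and, for $\lambda>0$,
\[
w(\lambda)=(1-\cos2\pi\lambda)\int_0^\infty e^{-\lambda u}(1-e^{-u})^d\,du.
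\]
Then $w\ge0$, and $w$ vanishes exactly at the integers. Integrate \eqref{eq:two} over $[x,x+2\pi i]$ and let $x\to0^+$. By monotone convergence,
\begin{align*}
\im\int_0^{2\pi}Q(iy)\,dy&=-\sum_\lambda\dim R_\lambda\,w(\lambda),\\
\im\int_0^{2\pi}Q(-iy)\,dy&=-\sum_\mu\dim\Omega_\mu\,w(\mu-d).
\end{align*}
The two integrals are complex conjugates, so the two non-negative sums add up to zero. Hence every degree $\lambda$ occurring in $R$ is an integer.

It follows that $Q$ has period $2\pi i$. Having no poles on $[0,2\pi i]$, it is entire. By \eqref{eq:two} it is bounded as $\re s\to-\infty$, and tends to $1$ as $\re s\to+\infty$. Thus $Q\equiv1$ and $H(s)=(1-e^{-s})^{-d}$. In particular $R_1\ne0$, and Lemma~\ref{lem:obata} shows that $Y$ is the unit round sphere.
\end{proof}

\section{Rescaled limits}\label{sec:limits}

Let $\mathcal L$ be the class of pointed Gromov--Hausdorff limits of sequences $(M,c_\nu g,x_\nu)$ whose unit balls about $x_\nu$ have volume bounded away from zero. The \emph{volume ratio} of a ball is its volume divided by that of the Euclidean ball of the same radius in $\R^{2n}$. We use the following results of Anderson, Colding and Cheeger--Colding \cite{Anderson,Colding,CC96,CC97}.
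\begin{enumerate}
\item[(L1)] Volumes of balls converge to their $2n$-dimensional Hausdorff measures in the limit. By a diagonal argument, $\mathcal L$ is closed under rescaling, change of base point and non-collapsed limits.
\item[(L2)] A space in $\mathcal L$ that contains a line splits off that line isometrically.
\item[(L3)] Tangent cones of spaces in $\mathcal L$ are metric cones over compact spaces of diameter at most $\pi$. So are the tangent cones at infinity of those with Euclidean volume growth. All these cones belong to $\mathcal L$.
\item[(L4)] The regular set, consisting of the points with tangent cone $\R^{2n}$, is an open smooth Ricci-flat manifold, on which the convergence is smooth. Its complement has codimension at least two.
\end{enumerate}
The complex structures are parallel, so a subsequence of them converges too. Hence $M$ approximates the regular set of every space in $\mathcal L$. The next proposition is an instance of the usual dimension reduction argument.

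\begin{proposition}\label{prop:limits}
If $M$ is not flat, then it approximates one of the following:
\begin{enumerate}
\item[(a)] $\C^l\times C$, where $C$ is a Ricci-flat K\"ahler cone whose link is not the unit round sphere, and is a circle of length less than $2\pi$ if $\dim C=1$;
\item[(b)] a complete flat manifold that is not simply connected;
\item[(c)] $\C^l\times N$, where $N$ is a compact simply connected K\"ahler manifold of positive dimension.
\end{enumerate}
\end{proposition}

\begin{proof}
The class $\mathcal L$ contains a space that is not isometric to $\R^{2n}$, namely $M$. Among all such spaces consider those of the form $X=\R^k\times Z$ with $k$ as large as possible.

\emph{Case 1: one of these spaces is a cone $X=\R^k\times C(Y)$.} A tangent cone at a point outside $\R^k\times\{o\}$ splits off $\R^{k+1}$, so it is Euclidean by the choice of $k$. Thus the singular set is $\R^k\times\{o\}$, and $Y$ is a compact smooth manifold. By (L4) it has positive dimension. It is connected, since otherwise $C(Y)$ would contain a line. It is not the unit round sphere, and if it is a circle then its length is less than $2\pi$.

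A non-zero parallel vector field $V$ on $C=C(Y)\setminus\{o\}$ would give the harmonic function $\langle V,r\partial_r\rangle$, which is homogeneous of degree one and has gradient $V$. Lemma~\ref{lem:obata} excludes this. So the parallel vector fields on $\R^k\times C$ are exactly the constant fields of $\R^k$. The complex structure therefore preserves both factors, and (a) holds.

\emph{Case 2: none of these spaces is a cone.} Fix one of them, $X=\R^k\times Z$. It has no singular points, because a tangent cone at such a point would be a non-Euclidean cone splitting off $\R^k$. So $X$ is a complete Ricci-flat manifold, and its asymptotic volume ratio is less than $1$ by the Bishop--Gromov theorem. This ratio must be zero, since otherwise a tangent cone at infinity would put us in Case~1.

We claim that $Z$ is compact. If not, let $\gamma$ be a ray in $\{0\}\times Z$. Choose $\rho(t)$ so that the ball $B(\gamma(t),\rho(t))$ of $X$ has volume ratio $1/2$. Then $\rho(t)/t\to0$. Indeed, if $\rho(t)\ge\varepsilon t$ for arbitrarily large $t$, then the inclusions $B(\gamma(t),\varepsilon t)\subset B(\gamma(0),(1+\varepsilon)t)$ give Euclidean volume growth. So a subsequence of $(X,\rho(t)^{-2}g_X,\gamma(t))$ converges to a space in $\mathcal L$ containing a line orthogonal to $\R^k$. This space splits off $\R^{k+1}$ by (L2). It has a ball of volume ratio $1/2$ by (L1), so it is not Euclidean. This contradicts the choice of $k$, and proves the claim.

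By the Cheeger--Gromoll theorem \cite{CG}, the universal covering of $X$ is the product of a Euclidean space and a compact simply connected manifold $N$. As $b_1(N)=0$, there is no non-zero parallel vector field on $N$, so the complex structure again preserves the factors. If $N$ is a point, then (b) holds. Otherwise we lift the approximation to the universal covering and obtain (c).
\end{proof}

\section{Compact factors and compact subvarieties}\label{sec:compact}

The following lemma is a form of Kodaira's stability theorem \cite{Kodaira}. We include a proof because our complex structures form a sequence rather than an analytic family.

\begin{lemma}\label{lem:kodaira}
Let $N$ be a compact connected K\"ahler manifold with $b_1(N)=0$, and let $B$ be the unit ball of $\C^l$. Let $J_\nu$ be integrable complex structures on a neighbourhood of $\bar B\times N$ that converge smoothly to the product structure. For large $\nu$, every point of $\frac12B\times N$ lies on a $J_\nu$-complex submanifold which is the graph of a map $u\colon N\to B$ with $\|u\|_{C^{2,\alpha}}<2$.
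\end{lemma}

\begin{proof}
Let $t^a$ be the coordinates of $\C^l$, and let $y^j$ be local holomorphic coordinates on $N$. Let $\tau^a$ and $\eta^j$ be the $(1,0)$-parts of $dt^a$ and $dy^j$ with respect to $J_\nu$. They form a basis of the $(1,0)$-forms of $J_\nu$, and the span of the $\eta^j$ does not depend on the coordinates. By integrability, $d\tau^a$ and $d\eta^j$ lie in the ideal generated by this basis, with coefficients that are $o(1)$ as $\nu\to\infty$.

Consider maps $u\colon N\to B$ with $\|u\|_{C^{2,\alpha}}<2$, and pull all forms back to $N$ by the graph of $u$. For large $\nu$ there is a unique decomposition
\[
\tau^a=P^a+\sum_jb^a_j\eta^j,
\]
where $P^a$ is a $(0,1)$-form for the fixed complex structure of $N$. The $b^a_j$ are uniformly bounded. The graph is $J_\nu$-complex if and only if $P_\nu(u):=(P^a)$ vanishes.

The form $P_\nu(u)$ is a smooth function of $(y,u,du)$, and this function converges smoothly to $\bar\partial u$. Fix $y_0\in N$, and consider the maps
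\[
u\longmapsto\bigl(\bar\partial^*P_\nu(u),\,u(y_0)\bigr)
\]
from $C^{2,\alpha}$ to $C^{0,\alpha}_0\times\C^l$, where the subscript denotes mean zero. They converge in $C^1$ to the linear isomorphism $u\mapsto(\bar\partial^*\bar\partial u,u(y_0))$, uniformly in $y_0$. By the inverse function theorem, for large $\nu$ and every $(t_0,y_0)\in\frac12B\times N$ there is a map $u$, close to the constant $t_0$, with $u(y_0)=t_0$ and $\bar\partial^*P_\nu(u)=0$.

It remains to show that $P=P_\nu(u)$ vanishes. Differentiate the decomposition of $\tau^a$ and reduce modulo the $\eta^j$. Since $\tau^a\equiv P^a$, integrability gives $dP^a\equiv\sum_bo(1)\wedge P^b$. Modulo the $\eta^j$, each $dy^j$ is a combination of the $d\bar y^k$ with coefficients $o(1)$. Hence
\[
|\bar\partial P|\le o(1)\,(|P|+|\nabla P|).
\]
On the other hand $H^{0,1}(N)=0$ and $\bar\partial^*P=0$, so $\|P\|_{H^1}\le C\|\bar\partial P\|_{L^2}$ with $C$ depending only on $N$. For large $\nu$ this forces $P=0$.
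\end{proof}

We recall the properties of Barlet's space $\mathcal C$ of compact $e$-dimensional cycles in $M$ that we need \cite{BM}. It is a reduced complex space, and the incidence set $\{(Z,x):x\in|Z|\}$ is analytic in $\mathcal C\times M$. Supports vary continuously in the Hausdorff distance. The cycles that are reducible or non-reduced form a closed analytic subset. Volume is locally constant on $\mathcal C$, because $M$ is K\"ahler. Finally, by Bishop's theorem, cycles of bounded volume supported in a fixed compact set form a relatively compact subset.

\begin{proposition}\label{prop:cover}
In case \textup{(c)} of Proposition~\ref{prop:limits}, there is $\Lambda>0$ such that every point of $M$ lies on a compact connected analytic subset of positive dimension and of diameter at most $\Lambda$.
\end{proposition}

\begin{proof}
Let $e=\dim N$. Fix a large $\nu$, and apply Lemma~\ref{lem:kodaira} to $J_\nu=\Psi_\nu^*J$. The images of the graphs under $\Psi_\nu$ are irreducible compact $e$-dimensional subvarieties of $M$, and they cover an open set. They have bounded volume and lie in a fixed compact set. So they belong to finitely many irreducible components of $\mathcal C$.

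Let $T$ be one of these components. All its members have the same volume $V$. The reduced irreducible cycles are dense in $T$, so all its members have connected support. By Lelong's inequality in the Bochner charts, an $e$-dimensional analytic set through $x$ has volume at least $v_0(n)>0$ in $B(x,r_0)$. Hence the members of $T$ have diameter at most $\Lambda=2r_0(V/v_0+1)$.

Since $M$ is complete, the members of $T$ that meet a given compact set all lie in a larger compact set. The projection of the incidence set of $T$ to $M$ is therefore proper. By Remmert's theorem its image is an analytic subset of $M$. Finitely many such images cover an open set, so one of them is all of $M$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We argue by induction on the complex dimension $n$. For $n=1$, a Ricci-flat metric is flat. Let $n\ge2$. Ricci-flat K\"ahler metrics are real analytic, so it suffices to prove that the immersed germ is flat. By Theorem~\ref{thm:complete} we may assume that $M$ is complete and that $f\colon M\to\CP^\infty$ is a global K\"ahler immersion, as in the preceding sections. Suppose that $M$ is not flat, and apply Proposition~\ref{prop:limits}.

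In case (a), the cone $C$ has a closed Reeb orbit of period less than $2\pi$. This is Theorem~\ref{thm:reeb} if $\dim C\ge2$, and the link is such an orbit if $\dim C=1$. This contradicts Proposition~\ref{prop:cone}. Case (b) contradicts Proposition~\ref{prop:flat}.

In case (c), let $\Lambda$ be given by Proposition~\ref{prop:cover}. By Lemma~\ref{lem:det}, $M$ is not compact, so it contains a ray $\gamma$. By the bounds in Theorem~\ref{thm:complete}, a subsequence of $(M,g,\gamma(\nu))$ converges smoothly to a complete Ricci-flat K\"ahler manifold $X$. This gives an approximation with $c_\nu=1$, in which the $\Psi_\nu$ are embeddings whose images eventually contain $B(\gamma(\nu),\Lambda+1)$.

We claim that $X$ is projectively induced near each of its points $x$. Consider the Bochner charts of $M$ centred at $\Psi_\nu(x)$. By Lemma~\ref{lem:radius}, their kernels $\langle F_\nu(z),F_\nu(w)\rangle$ are uniformly bounded on $B_{1/(2n)}\times B_{1/(2n)}$. After passing to a subsequence, the kernels converge locally uniformly to a kernel $K$, and the charts converge to a holomorphic chart of $X$ at $x$. In this chart $\log K(z,\bar z)$ is the diastasis of $X$ centred at $x$. The coefficient matrix of $K-1$ is a limit of positive semidefinite matrices, so Calabi's criterion proves the claim.

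The manifold $X$ contains a line, so it has a non-zero parallel vector field \cite{CG}. It is therefore locally a K\"ahler product $\C\times X'$. The factor $X'$ is Ricci-flat, projectively induced and of dimension $n-1$. By induction it is flat. Hence $X$ is flat, and $X=\C^n$ by Proposition~\ref{prop:flat}.

For large $\nu$, the function $|z|^2\circ\Psi_\nu^{-1}$ is then strictly plurisubharmonic on $B(\gamma(\nu),\Lambda+1)$. By Proposition~\ref{prop:cover}, this ball contains a compact analytic set of positive dimension. This contradicts the maximum principle, and so $M$ is flat.
\end{proof}

\end{document}
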